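\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\renewcommand{\P}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}

\title[Weak approximation on $M_{1,11}$]{Weak approximation on the moduli space of $11$-pointed curves of genus $1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli space $M_{1,11}$ satisfies weak approximation over $\Q$, and over every number field of degree at most $3$. This variety has Kodaira dimension $0$. To our knowledge it is the first variety with rational points that is shown to satisfy weak approximation without being rationally connected. The proof combines the action of $\GL_{10}(\Z)$ on the marked points with a birational involution of $M_{1,11}$ that changes the underlying curve.
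\end{abstract}

\maketitle

\section*{Introduction}

The moduli spaces $M_{1,n}$ of pointed curves of genus $1$ have very explicit birational models, constructed by Smyth \cite{Sm}, Lekili--Polishchuk \cite{LP} and Polishchuk \cite{P}. The charts of \cite[Sec.\ 2.1]{P} are built, up to notation, on the equations
\begin{equation}\label{system}\tag{$*$}
y_i^2=x_i^3+\alpha x_i+\beta,\qquad i=1,\ldots,n-1,
\end{equation}
in which $\alpha$, $\beta$, $x_i$, $y_i$ are all unknowns. Here we use the birational geometry of $M_{1,n}$ to find the closure of its set of rational points, in the first case where $M_{1,n}$ is not a rational variety.

Recall that a smooth geometrically irreducible variety $V$ over a number field $K$, with $V(K)\neq\emptyset$, satisfies {\it weak approximation} if $V(K)$ is dense in $\prod_{v\in S}V(K_v)$ for every finite set of places $S$. This property is birationally invariant. It holds for $M_{1,n}$ with $n\le 10$, since these varieties are rational (see \cite{Be}). For $n=11$ the cusp form $\Delta$ of weight $12$ gives a nonzero holomorphic form of top degree. In fact, $M_{1,11}$ has Kodaira dimension $0$ and is birational to a (singular) Calabi--Yau variety, while $M_{1,n}$ has Kodaira dimension $1$ for $n\ge 12$ (see \cite{BF}, \cite{PR}). In particular, $M_{1,11}$ is not uniruled.

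\medskip

\noindent
{\bf Theorem A} (=Thm.\ \ref{WA-thm}). {\it Let $K$ be a number field of degree at most $3$, for example $K=\Q$. Then every smooth variety over $K$, birational to $M_{1,11}$, satisfies weak approximation.}

\medskip

Concretely, suppose that we are given an elliptic curve with ten points over $\R$ and over each of finitely many fields $\Q_p$. Then one elliptic curve over $\Q$, with ten rational points, approximates all these data as closely as we wish. The ten points can be taken to be linearly independent (see Corollary \ref{indep-cor}). Theorem A also implies that $M_{1,11}$ has the Hilbert property over every number field (see Corollary \ref{HP-cor}).

Weak approximation has been studied mostly for rationally connected varieties (see the survey \cite{W}). For K3 surfaces Skorobogatov conjectured that it holds up to the Brauer--Manin obstruction, but the known results are considerably weaker. They include potential Zariski density on elliptic K3 surfaces \cite{BT}, density in the real points of some diagonal quartics \cite{LML}, and $p$-adic density for particular surfaces and particular primes \cite{SD}, \cite{Pa}. The Hilbert property, which is a consequence of weak approximation, was proved for the Fermat quartic by Corvaja and Zannier \cite{CZ}, and for further non-unirational varieties by Demeio \cite{De}. We know of no earlier example of a variety that is not rationally connected and is proved to satisfy weak approximation, even after discarding a finite set of places.

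We deduce Theorem A from a statement about birational automorphisms. Let $X_r$ be the moduli space of elliptic curves with $r$ points, which are allowed to coincide (see Sec.\ \ref{X-sec}). It is birational to $M_{1,r+1}$, and it embeds into $X_{10}$ by setting the remaining points equal to zero. The group $\GL_{10}(\Z)$ acts on $X_{10}$ by linear substitutions of the points. We construct one more birational automorphism of $X_{10}$, an involution $\sigma$ defined over $\Q$. Let $\Gamma$ be the group generated by $\sigma$ and $\GL_{10}(\Z)$.

\medskip

\noindent
{\bf Theorem B} (=Thm.\ \ref{density-thm}). {\it Let $(k_v)_{v\in S}$ be a finite family of local fields of characteristic $0$. Assume that for each prime $p$ the degrees over $\Q_p$ of the $p$-adic members of the family add up to at most $3$. Then for any nonempty open subsets $U_v\subset X_{10}(k_v)$ there exists one element $\gamma\in\Gamma$ such that $\gamma(U_v)$ meets $X_3(k_v)$ for all $v\in S$.}

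\medskip

Thus, the $\Gamma$-translates of a single rational subvariety are dense at all the places of $S$ simultaneously. The proof treats the places one at a time. Over one local field, linear substitutions bring any point close to the locus where several of the ten points vanish. Each new place uses up some of these vanishing coordinates, so this alone handles only a bounded number of places. The involution $\sigma$ restores them. It is not defined along $X_8$, and it stretches an arbitrarily small neighborhood of a general point of $X_8$ along a pencil of elliptic curves, up to a member on which one more point vanishes. This happens over all local fields at once.

Spreading rational points by means of several fibrations is the method of \cite{LML}, \cite{SD}, \cite{CZ} and \cite{De}. The geometric ingredients of $\sigma$ are also known: it acts on Schoen's fiber products of rational elliptic surfaces \cite{Sch}, and preserves fiber products of two conics, of the kind used to raise ranks by N\'eron \cite{Ne} and Salgado \cite{Sa} (see Remark \ref{Schoen-rem}). What we add is the use of the indeterminacy of $\sigma$ to make different places independent of each other.

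Section \ref{bir-sec} is algebraic: we describe $X_{10}$ by curves of bidegree $(2,2)$ and define $\sigma$ by explicit formulas. In Section \ref{local-sec} we pass to local fields. The behavior of $\sigma$ near $X_8$ is computed in Sec.\ \ref{limit-sec}, and two approximation lemmas for linear substitutions are proved in Sec.\ \ref{linear-sec}. Theorems B and A are proved in Sec.\ \ref{density-sec}, and Sec.\ \ref{cons-sec} contains consequences and a discussion of the limits of the method.

\medskip

\noindent
{\it Conventions.} Varieties are defined over $\Q$ unless stated otherwise. A {\it local field} is $\R$, $\C$ or a finite extension of $\Q_p$. For a variety $V$ and a local field $k$, the set $V(k)$ carries the analytic topology. We use two standard consequences of the implicit function theorem. If $V$ is smooth and geometrically irreducible, then the $k$-points of a nonempty Zariski open subset are dense in $V(k)$. If $V\to V'$ is a dominant morphism of two such varieties, then the image of a nonempty open subset of $V(k)$ contains a nonempty open subset of $V'(k)$.

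\section{Birational automorphisms of $M_{1,11}$}\label{bir-sec}

\subsection{The varieties $X_r$ and linear substitutions}\label{X-sec}

For $r\ge1$ consider the data $(E;P_1,\ldots,P_r)$, where $E$ is an elliptic curve and $P_i$ are points of $E$, possibly equal to each other or to the origin. The data with no nontrivial automorphisms have a fine moduli space $X_r$. It is the quotient of an open subset in the $r$th fiber power of the Weierstrass family
$$y^2=x^3+\alpha x+\beta,\qquad 4\alpha^3+27\beta^2\neq0,$$
by the free action of $\G_m$ rescaling the coordinates. Hence, $X_r$ is a smooth geometrically irreducible variety of dimension $r+1$, birational to $M_{1,r+1}$. Since $\G_m$-torsors are Zariski locally trivial, the universal curve has a Weierstrass equation near every point of $X_r$.

We set $X=X_{10}$, and for $r\le10$ we identify $X_r$ with the closed subvariety
$$\{P_{r+1}=\ldots=P_{10}=0\}\subset X.$$
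A matrix $(m_{ij})\in\GL_{10}(\Z)$ acts by $P_i\mapsto\sum_j m_{ij}P_j$. This does not change the subgroup generated by the points, so it is a regular automorphism of $X$. If $10-r$ integral linear forms in $P_1,\ldots,P_{10}$ are part of a basis of $\Z^{10}$, then their common zero locus is a $\GL_{10}(\Z)$-translate of $X_r$.

\subsection{Pencils of curves of bidegree $(2,2)$}\label{pencil-sec}

Let $(x,y)$ be the affine coordinates on $\P^1\times\P^1$. We fix the three points
$$o=(0,0),\qquad p_3=(\infty,\infty),\qquad p_4=(1,1).$$
For $r\ge4$ let $X_r^\circ\subset X_r$ be the open subset on which the points
\begin{equation}\label{open-eq}
P_1-P_2,\ \ P_3,\ \ P_4,\ \ P_3-P_4,\ \ P_3-P_j,\ \ P_4-P_j,\ \ P_3+P_4-P_j
\end{equation}
are all nonzero, where $j=1,2$.

\begin{lem}\label{model-lem}
The variety $X_r^\circ$ is isomorphic to the variety of collections $(C;p_5,\ldots,p_r)$, where $C\subset\P^1\times\P^1$ is a smooth curve of bidegree $(2,2)$ through $o,p_3,p_4$, and $p_5,\ldots,p_r$ are points of $C$. Under this isomorphism $E=C$ with the origin $o$, one has $P_i=p_i$ for $i\ge3$, and the points $P_1,P_2$ are given by the equalities of divisors
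$$C\cap\{x=0\}=(o)+(P_1),\qquad C\cap\{y=0\}=(o)+(P_2).$$
In particular, $X_4^\circ$ is an open subset of $\P^5$.
\end{lem}

\begin{proof}
Let $(E;P_\bullet)$ be given, and denote the origin of $E$ by $o$. The linear system $|(o)+(P_j)|$ defines a map of degree $2$ to a projective line. Two points $P,Q$ have the same image if and only if $P=Q$ or $P+Q=P_j$. So the conditions \eqref{open-eq} say that the two linear systems are different, and that each of them separates $o$, $P_3$ and $P_4$.

Under these conditions there is a unique coordinate on each of the two lines taking the values $0,\infty,1$ at $o,P_3,P_4$. The resulting map $E\to\P^1\times\P^1$ is birational onto a curve of bidegree $(2,2)$. That curve has arithmetic genus $1$, so the map is an embedding. Conversely, the two projections of a smooth curve of bidegree $(2,2)$ are given by two different complete linear systems of degree $2$. Both constructions work in families and are inverse to each other. Finally, the three points $o,p_3,p_4$ impose independent conditions on the $9$-dimensional space of forms of bidegree $(2,2)$.
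\end{proof}

For $z=(C;p_5,\ldots,p_8)\in X_8^\circ$ we view the divisor
$$Z=(o)+(p_3)+\ldots+(p_8)$$
on $C$ as a subscheme of length $7$ in $\P^1\times\P^1$. Let $\Pi_z$ be the space of forms of bidegree $(2,2)$ vanishing on $Z$.

\begin{lem}\label{pencil-lem}
The spaces $\Pi_z$ form a vector bundle of rank $2$ on $X_8^\circ$. The base scheme of the pencil $\Pi_z$ is the divisor $Z+(R)$ on $C$, where
$$R=2P_1+2P_2-P_3-\ldots-P_8.$$
If $C'$ is a smooth member of $\Pi_z$ and $z'=(C';p_5,\ldots,p_8)$, then $\Pi_{z'}=\Pi_z$.
\end{lem}

\begin{proof}
Put $L=\OO(2,2)|_C=\OO_C(4(o)+2(P_1)+2(P_2))$. The restriction map $H^0(\OO(2,2))\to H^0(C,L)$ is surjective, and its kernel is spanned by the equation of $C$. The line bundle $L(-Z)$ has degree $1$. So it has a one-dimensional space of sections, and these vanish at $R$. This gives the first two assertions. For the last one, note that $Z$ is a subscheme of the smooth curve $C'$. Such a subscheme is determined by its lengths at the points of its support, so $Z$ is also the divisor $(o)+(p_3)+\ldots+(p_8)$ on $C'$.
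\end{proof}

Assume that $P_5,\ldots,P_8$ and $R$ are nonzero. Then $o$ is a reduced point of the base scheme. So $\Pi_z$ has a unique basis of the form
\begin{equation}\label{FG-eq}
F=x+\ldots,\qquad G=y+\ldots,
\end{equation}
where the dots stand for terms of total degree $\ge2$. We set $C_t=\{F=tG\}$ and $C_\infty=\{G=0\}$. The curve $C_0$ is the only member tangent to $\{x=0\}$ at $o$. Hence, $C=C_0$ if and only if $P_1=0$. Similarly, $C=C_\infty$ if and only if $P_2=0$.

\begin{defi}
Let $X_8^*\subset X_8^\circ$ be the open subset on which $P_5,\ldots,P_8,R$ are nonzero and $C_0$ is smooth. We define a morphism
$$\rho:X_8^*\to X_8^\circ\cap\{P_1=0\},\qquad \rho(C;p_5,\ldots,p_8)=(C_0;p_5,\ldots,p_8).$$
\end{defi}

For $4\le r\le8$ we consider the subvarieties
$$Y_r=\{P_r=P_{r+1}=\ldots=P_8\}\subset X_8,\qquad Y_r'=Y_r\cap\{P_1=0\},$$
so that $Y_8=X_8$. By Sec.\ \ref{X-sec}, they are $\GL_{10}(\Z)$-translates of $X_r$ and $X_{r-1}$, respectively.

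\begin{lem}\label{retraction-lem}
For $4\le r\le8$ the open set $Y_r\cap X_8^*$ is nonempty, and $\rho$ restricts to a dominant morphism $Y_r\cap X_8^*\to Y'_r$.
\end{lem}

\begin{proof}
The map $\rho$ does not move the points $p_i$ in $\P^1\times\P^1$, so it sends $Y_r\cap X_8^*$ to $Y_r'$. On $Y_r'$ each of the expressions \eqref{open-eq}, and each of $P_5,\ldots,P_8,R$, is a nonzero linear form in the free points $P_2,\ldots,P_r$. So none of them vanishes at a general point $z\in Y_r'$. For such $z$ the curve $C_0=C$ is smooth. Hence, $z\in X_8^*$ and $\rho(z)=z$.
\end{proof}

\subsection{The involution $\sigma$}\label{sigma-sec}

We begin with a formula for an involution of a curve of bidegree $(2,2)$ with a given point. Let
$$\Phi(u,w)=\sum_{0\le i,j\le2}\phi_{ij}u^iw^j,\qquad \phi_{00}=0,\quad \phi_{10}\phi_{01}\neq0.$$
Then
$$\frac{\Phi}{u^2w^2}=\Bigl(\frac{\phi_{10}}u+\phi_{20}\Bigr)\frac1{w^2}+\Bigl(\frac{\phi_{01}}w+\phi_{02}\Bigr)\frac1{u^2}+\frac{\phi_{11}}{uw}+\frac{\phi_{12}}u+\frac{\phi_{21}}w+\phi_{22}.$$
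In terms of the variables
\begin{equation}\label{AB-eq}
A=\phi_{01}\Bigl(\frac1u+\frac{\phi_{20}}{\phi_{10}}\Bigr),\qquad B=\phi_{10}\Bigl(\frac1w+\frac{\phi_{02}}{\phi_{01}}\Bigr)
\end{equation}
the first summand is a linear combination of $AB^2$, $AB$ and $A$, and the second is a linear combination of $A^2B$, $AB$ and $B$. The coefficients of $AB^2$ and $A^2B$ are both equal to $(\phi_{10}\phi_{01})^{-1}$. Hence,
\begin{equation}\label{cubic-eq}
\frac{\phi_{10}\phi_{01}}{u^2w^2}\,\Phi=A(AB+d)+B(AB+e)+cAB+f
\end{equation}
for uniquely determined $c,d,e,f\in\Z[\phi_{ij},\phi_{10}^{-1},\phi_{01}^{-1}]$. Put
\begin{equation}\label{inv-eq}
A'=B\,\frac{AB+e}{AB+d},\qquad B'=A\,\frac{AB+d}{AB+e}.
\end{equation}

Let us call a triple $(\Phi;u,w)$, with $\Phi$ as above and $u,w$ scalars, {\it regular} if
$$uw\neq0,\quad (AB+d)(AB+e)\neq0,\quad A'\neq\frac{\phi_{01}\phi_{20}}{\phi_{10}},\quad B'\neq\frac{\phi_{10}\phi_{02}}{\phi_{01}}.$$
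For a regular triple, $(A',B')$ corresponds under \eqref{AB-eq} to a unique pair of nonzero scalars $(u',w')$.

\begin{lem}\label{inv-lem}
(i) The map $(\Phi;u,w)\mapsto(\Phi;u',w')$ is an involution of the variety of regular triples. If $\Phi(u,w)=0$ then $\Phi(u',w')=0$.

\noindent
(ii) Regularity is preserved by, and the involution commutes with, multiplication of $\Phi$ by a nonzero scalar, as well as the rescaling
$$(\Phi;u,w)\mapsto(\Phi_\eps;u/\eps,w/\eps),\qquad \Phi_\eps(u,w)=\eps^{-2}\Phi(\eps u,\eps w),\quad\eps\neq0.$$

\noindent
(iii) Let $\Phi=-u-sw-uw$ with $s\neq0$. Then every triple $(\Phi;u,w)$ with $uw\neq0$ is regular, and $(u',w')=(sw,u/s)$.
\end{lem}

\begin{proof}
(i) We have $A'B'=AB$, and \eqref{inv-eq} interchanges the terms $A(AB+d)$ and $B(AB+e)$. So \eqref{inv-eq} is an involution preserving the right-hand side of \eqref{cubic-eq}. Both assertions follow.

\noindent
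(ii) Multiplying $\Phi$ by $\lambda$ multiplies $A,B,A',B'$ by $\lambda$, and $d,e$ by $\lambda^2$. The rescaling replaces $\phi_{ij}$ by $\eps^{i+j-2}\phi_{ij}$. It changes neither $A$, $B$, nor the left-hand side of \eqref{cubic-eq}, so it does not change $d$ and $e$.

\noindent
(iii) Here $A=-s/u$, $B=-1/w$, and \eqref{cubic-eq} equals $AB(A+B-1)$. So $d=e=0$ and $(A',B')=(B,A)$.
\end{proof}

Now let $\xi=(C;p_5,\ldots,p_8,p,q)$ be a point of $X^\circ_{10}$, where we write $p,q$ for $p_9,p_{10}$. Let $z=(C;p_5,\ldots,p_8)$, and let $F,G$ be any basis of $\Pi_z$. Assume that $p$ and $q$ lie in $\A^2$, and define $a,b,u_0,w_0$ by
$$p=(a,\,b+w_0),\qquad q=(a+u_0,\,b).$$
Consider the polynomial
\begin{equation}\label{Phi-eq}
\Phi(u,w)=F(a,b+w)\,G(a+u,b)-G(a,b+w)\,F(a+u,b).
\end{equation}
It has bidegree at most $(2,2)$, and up to a scalar it depends only on $\Pi_z$ and $(a,b)$. Clearly $\Phi(0,0)=0$. Also, $\Phi(u_0,w_0)=0$, since $p$ and $q$ lie on the same member of the pencil.

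\begin{defi}\label{sigma-def}
Let $\Omega\subset X_{10}^\circ$ be the open subset given by the following conditions:
\begin{itemize}
\item $p,q\in\A^2$, and $p$ is not a base point of $\Pi_z$;
\item $\phi_{10}\phi_{01}\neq0$, and the triple $(\Phi;u_0,w_0)$ is regular;
\item the point $p'=(a,b+w_0')$ is not a base point of $\Pi_z$, and the member $C'$ of $\Pi_z$ through $p'$ is smooth.
\end{itemize}
For $\xi\in\Omega$ we put $q'=(a+u_0',b)$ and
$$\sigma(\xi)=(C';p_5,\ldots,p_8,p',q').$$
\end{defi}

The equation $\Phi(u'_0,w'_0)=0$ of Lemma \ref{inv-lem}(i) says that $q'\in C'$, so $\sigma$ is a morphism $\Omega\to X_{10}^\circ$. By Lemma \ref{pencil-lem}, the points $\xi$ and $\sigma(\xi)$ have the same pencil. They also have the same $(a,b)$, and hence the same $\Phi$. It follows that $\sigma(\xi)\in\Omega$ and $\sigma(\sigma(\xi))=\xi$. We will see in Proposition \ref{limit-prop} that $\Omega$ is nonempty. Thus, $\sigma$ is a birational involution of $X$, defined over $\Q$.

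\begin{rem}\label{Schoen-rem}
The formulas have the following meaning, which is not used below. A general pencil $\Pi_z$ defines a rational elliptic surface $T\to\P^1$, and the pairs $(p,q)$ on a common member form the threefold $T\times_{\P^1}T$ of \cite{Sch}. The map $(p,q)\mapsto(a,b)$ fibers this threefold into curves of genus $1$, each of which is the fiber product of two conics on $T$ and dominates $\P^1$. The diagonal $p=q$ is a rational section of this fibration, and $\sigma$ is the inversion with respect to it.
\end{rem}

\section{Points over local fields}\label{local-sec}

\subsection{The involution near $X_8$}\label{limit-sec}

In the model of Lemma \ref{model-lem} the subvariety $X_8\subset X$ is given by $p=q=o$. The following computation is the key step of the paper.

\begin{prop}\label{limit-prop}
Let $k$ be a local field, and let $z\in X_8^*(k)$ be a point with $P_1\neq0$ and $P_2\neq0$. Then for every neighborhood $U$ of $z$ in $X(k)$, the point $\rho(z)$ lies in the closure of $\sigma(U\cap\Omega(k))$. In particular, $\Omega$ is nonempty.
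\end{prop}

\begin{proof}
Write $z=(C;p_5,\ldots,p_8)$, and let $F,G$ be the basis \eqref{FG-eq}. Since $P_1$ and $P_2$ are nonzero, we have $C=C_t$ with $t\in k^*$. Fix $s\in k^*$ so small that $s\neq t$ and $C_{s^2/t}$ is smooth. This is possible because $C_0$ is smooth.

The tangent line to $C$ at $o$ is $x=ty$. By the implicit function theorem, for small $\eps\in k^*$ the curve $C$ has $k$-points
$$p_\eps=\bigl(s\eps,\ (s/t)\eps+O(\eps^2)\bigr),\qquad q_\eps=\bigl(t\eps+O(\eps^2),\ \eps\bigr).$$
The points $\xi_\eps=(C;p_5,\ldots,p_8,p_\eps,q_\eps)$ tend to $z$ as $\eps\to0$. For $\xi_\eps$ we have $a=s\eps$, $b=\eps$, and
$$u_0/\eps\to t-s,\qquad w_0/\eps\to s/t-1.$$
Let $\Phi$ be the polynomial \eqref{Phi-eq} of $\xi_\eps$. By \eqref{FG-eq}, the polynomials $\eps^{-1}F(\eps x,\eps y)$ and $\eps^{-1}G(\eps x,\eps y)$ tend coefficientwise to $x$ and $y$. Hence,
$$\eps^{-2}\Phi(\eps u,\eps w)\ \to\ s\cdot1-(1+w)(s+u)=-u-sw-uw.$$
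So the rescaled triples $(\Phi_\eps;u_0/\eps,w_0/\eps)$ converge to
$$(-u-sw-uw;\ t-s,\ s/t-1).$$
This triple is regular by Lemma \ref{inv-lem}(iii), since $s\neq t$. Regularity is an open condition and the involution is continuous. Therefore, by Lemma \ref{inv-lem}(ii,iii), the triple $(\Phi;u_0,w_0)$ is regular for small $\eps$, and
$$u_0'/\eps\to s^2/t-s,\qquad w_0'/\eps\to t/s-1.$$
In other words,
$$\eps^{-1}p'_\eps\to(s,\ t/s),\qquad \eps^{-1}q'_\eps\to(s^2/t,\ 1).$$

It follows that $G(p_\eps)$ and $G(p'_\eps)$ are nonzero for small $\eps$, so neither point is a base point. The member of the pencil through $p'_\eps$ has the parameter
$$F(p'_\eps)/G(p'_\eps)\ \to\ s^2/t,$$
so it is smooth for small $\eps$. Thus, $\xi_\eps\in U\cap\Omega(k)$ for small $\eps$, and
$$\sigma(\xi_\eps)\ \to\ (C_{s^2/t};p_5,\ldots,p_8,o,o).$$
This limit lies in the closure of $\sigma(U\cap\Omega(k))$. Letting $s\to0$ we conclude that $\rho(z)$ lies in this closure as well. For the last assertion take $k=\C$; a point $z$ as in the statement exists by Lemma \ref{retraction-lem}.
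\end{proof}

\subsection{Producing linear relations}\label{linear-sec}

We call a finite family of local fields $(k_v)_{v\in S}$ {\it admissible} if for every prime $p$
$$\sum_{v|p}[k_v:\Q_p]\le3,$$
where the sum is over the $p$-adic members of the family. There is no condition on the archimedean members. Any subfamily of an admissible family is admissible.

The first lemma concerns a single field.

\begin{lem}\label{one-place-lem}
Let $k$ be archimedean, or of degree at most $3$ over $\Q_p$. Let $U\subset X(k)$ be a nonempty open subset. Then there exists $M\in\GL_{10}(\Z)$, acting as the identity on $X_3$, such that $M(U)$ meets $X_8(k)$.
\end{lem}

\begin{proof}
Pick a point of $U$ and keep its $E,P_1,P_2,P_3$ fixed. Let $V\subset E(k)^7$ be the nonempty open set of all $\mathbf P=(P_4,\ldots,P_{10})$ that give points of $U$. We claim that there exist $\mathbf P\in V$ and a subgroup $H\subset E(k)$ such that $\mathbf P+H^7\subset V$, and the image of the homomorphism
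\begin{equation}\label{hom-eq}
\Z^7\to E(k)/H,\qquad (n_i)\mapsto\sum n_iP_i,
\end{equation}
is a finite group with at most $5$ generators.

If $k$ is archimedean then the torsion points are dense in $E(k)$. We take $\mathbf P$ to be torsion and $H=0$; a finite subgroup of $E(k)$ has at most $2$ generators. If $k$ is $p$-adic then $E(k)$ has an open subgroup of finite index isomorphic to the ring of integers $\OO_k$ (see \cite[Prop.\ VII.6.3]{Si}). Hence, for every prime $\ell$,
$$|E(k)/\ell E(k)|=|E(k)[\ell]|\cdot|\OO_k/\ell\OO_k|\le\ell^5.$$
So every finite quotient of $E(k)$, and every subgroup of such a quotient, has at most $5$ generators. We take any $\mathbf P\in V$ and a small open subgroup $H$. This proves the claim.

By the claim, at least two of the seven invariant factors of the kernel of \eqref{hom-eq} are equal to $1$. So there is a matrix $M_0\in\GL_7(\Z)$ whose last two rows lie in this kernel. Then the set $M_0(V)$ contains $M_0\mathbf P+H^7$, and the last two coordinates of $M_0\mathbf P$ lie in $H$. Hence, $M_0(V)$ contains a point whose last two coordinates vanish. We take $M=\operatorname{diag}(1,1,1,M_0)$.
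\end{proof}

The second lemma turns approximate relations into exact ones at all places simultaneously.

\begin{lem}\label{capture-lem}
Let $(k_v)_{v\in S}$ be an admissible family, and let $3\le r\le10$. For each $v$ let $U_v\subset X(k_v)$ be an open subset whose closure contains a nonempty open subset $V_v$ of $X_r(k_v)$. Then there exists $M\in\GL_{10}(\Z)$ such that $M(U_v)$ meets $X_r(k_v)$ for all $v\in S$.
\end{lem}

\begin{proof}
We will find points of the sets $U_v$ at which $P_{r+1},\ldots,P_{10}$ are integral linear combinations of $P_1,P_2,P_3$, with coefficients independent of $v$. Pick $\eta_v\in V_v$ for every $v$.

{\it Step 1: logarithms.} Let $k_v$ be $p$-adic, with the ring of integers $\OO_v$. On a neighborhood of $\eta_v$ in $X(k_v)$ the universal curve has a Weierstrass equation with continuous coefficients in $\OO_v$. For $\xi$ in this neighborhood let $H_\xi\subset E_\xi(k_v)$ be the subgroup of points of the formal group with the parameter in $p^2\OO_v$. It has finite index, and the formal logarithm is an isomorphism of $\Z_p$-modules
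$$\log:H_\xi\to p^2\OO_v$$
(see \cite[Thm.\ IV.6.4, Prop.\ VII.6.3]{Si}). The union of the groups $H_\xi$ is open in the universal curve, and $\log$ is continuous on it. Choose an even integer $m>0$ such that $mP_1,mP_2,mP_3$ lie in $H_{\eta_v}$ at $\eta_v$, for all nonarchimedean $v$.

{\it Step 2: the $p$-adic places.} Fix a prime $p$, and consider the vectors
$$\ell_j=\bigl(\log(mP_j)\bigr)_{v|p}\in\bigoplus_{v|p}k_v,\qquad j=1,2,3,$$
computed at the points $\eta_v$. Translating $P_j$ by small elements of the groups $H_{\eta_v}$ keeps $\eta_v$ in $V_v$ and moves $\ell_j$ through an open set. The space $\bigoplus_{v|p}k_v$ has dimension at most $3$ over $\Q_p$, so we may assume that $\ell_1,\ell_2,\ell_3$ span it. Then $L_p=\sum_j\Z_p\ell_j$ is an open subgroup. By Nakayama's lemma, $L_p$ does not change when the $\ell_j$ are changed by elements of $pL_p$.

For $i>r$ the point $P_i$ vanishes at $\eta_v$. Hence, we can choose points $\xi_v\in U_v$, for $v|p$, so close to $\eta_v$ that the following holds at these points:
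\begin{itemize}
\item $mP_1,mP_2,mP_3$ and $P_{r+1},\ldots,P_{10}$ lie in $H_{\xi_v}$;
\item the vectors $(\log(mP_j))_{v|p}$, $j=1,2,3$, still generate $L_p$;
\item $(\log P_i)_{v|p}\in L_p$ for all $i>r$.
\end{itemize}
So there are $c_{ij}^{(p)}\in\Z_p$ such that
\begin{equation}\label{padic-eq}
P_i=\sum_{j=1}^3c_{ij}^{(p)}\,(mP_j)\quad\text{at $\xi_v$, for all $v|p$ and all $i>r$.}
\end{equation}

{\it Step 3: the archimedean places.} For archimedean $v$ choose $\xi_v\in U_v$ so close to $\eta_v$ that $P_{r+1},\ldots,P_{10}$ lie in the identity component of $E_{\xi_v}(k_v)$. Let $T$ be the product of these identity components over all archimedean $v$. It is a compact real torus. Since $m$ is even, $mP_1,mP_2,mP_3$ also define points of $T$. By Kronecker's theorem, after a small change of $P_1$, keeping $\xi_v$ in $U_v$, we may assume that $mP_1$ generates a dense subgroup of $T$. As $T$ is connected, the same holds for every nonzero multiple of $mP_1$.

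{\it Step 4: integral coefficients.} Let $N$ be a large power of the product of all the residue characteristics in the family. By the Chinese remainder theorem there are integers $c_{ij}$ with $c_{ij}-c_{ij}^{(p)}\in N\Z_p$ for all these $p$. By Step 3, after adding to each $c_{i1}$ a suitable multiple of $N$, the point $\sum_jc_{ij}mP_j$ is as close as we like to $P_i$ in $T$. By \eqref{padic-eq}, it is also as close as we like to $P_i$ at every nonarchimedean place, once $N$ is large.

Since the sets $U_v$ are open, we may replace $P_i$ by $\sum_jc_{ij}mP_j$ for all $i>r$ in each $\xi_v$, without leaving $U_v$. The substitution
$$M:\ P_i\mapsto P_i\quad(i\le r),\qquad P_i\mapsto P_i-\sum_{j=1}^3c_{ij}mP_j\quad(i>r),$$
sends each of the resulting points to $X_r(k_v)$.
\end{proof}

\section{Weak approximation}\label{WA-sec}

\subsection{Density of the translates of $X_3$}\label{density-sec}

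Let $\Gamma$ be the group of birational automorphisms of $X$ generated by $\GL_{10}(\Z)$ and $\sigma$. For $\gamma\in\Gamma$ let $D_\gamma\subset X$ be the largest Zariski open subset on which $\gamma$ is an open embedding. It is defined over $\Q$. For a local field $k$ and an open subset $U\subset X(k)$ we write $\gamma(U)$ for the image of $U\cap D_\gamma(k)$. This set is open, it is nonempty if $U$ is nonempty, and
$$\gamma'(\gamma(U))\subset(\gamma'\gamma)(U).$$
So in the proofs below we are free to replace all the sets $U_v$ by their images under one element of $\Gamma$.

\begin{prop}\label{descent-prop}
Let $(k_v)_{v\in S}$ be an admissible family, and let $4\le r\le8$. Let $U_v\subset X(k_v)$ be open subsets such that $U_v$ meets $X_r(k_v)$ for all $v\in S$. Then there exists $\gamma\in\Gamma$ such that $\gamma(U_v)$ meets $X_{r-1}(k_v)$ for all $v\in S$.
\end{prop}

\begin{proof}
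Applying a linear substitution, we may assume that each $U_v$ meets $Y_r(k_v)$. Let $V_v$ be the set of points of $U_v\cap Y_r(k_v)$ which lie in $X_8^*$ and have $P_1\neq0$, $P_2\neq0$. By Lemma \ref{retraction-lem}, these conditions define a nonempty Zariski open subset of $Y_r$. So $V_v$ is a nonempty open subset of $Y_r(k_v)$.

By Proposition \ref{limit-prop}, the closure of $\sigma(U_v)$ contains $\rho(V_v)$. By Lemma \ref{retraction-lem}, the set $\rho(V_v)$ contains a nonempty open subset of $Y'_r(k_v)$. Choose $M'\in\GL_{10}(\Z)$ with $M'(Y'_r)=X_{r-1}$. Then for every $v$ the closure of $M'(\sigma(U_v))$ contains a nonempty open subset of $X_{r-1}(k_v)$. Since $r-1\ge3$, it remains to apply Lemma \ref{capture-lem}.
\end{proof}

\begin{thm}\label{density-thm}
Let $(k_v)_{v\in S}$ be an admissible family of local fields, and let $U_v\subset X(k_v)$ be nonempty open subsets. Then there exists $\gamma\in\Gamma$ such that $\gamma(U_v)$ meets $X_3(k_v)$ for all $v\in S$.
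\end{thm}

\begin{proof}
We use induction on $|S|$, the case $S=\emptyset$ being trivial. Fix $v_0\in S$. By the induction assumption, we may suppose that $U_v$ meets $X_3(k_v)$ for all $v\neq v_0$. The set $U_{v_0}$ is still open and nonempty.

By Lemma \ref{one-place-lem}, there is a linear substitution $M$, acting as the identity on $X_3$, such that $M(U_{v_0})$ meets $X_8(k_{v_0})$. For $v\neq v_0$ the set $M(U_v)$ still meets $X_3(k_v)\subset X_8(k_v)$. So $M(U_v)$ meets $X_8(k_v)$ for all $v\in S$. Now we apply Proposition \ref{descent-prop} to the whole family $S$, successively for $r=8,7,6,5,4$.
\end{proof}

\begin{thm}\label{WA-thm}
Let $K$ be a number field, and let $V$ be a smooth geometrically irreducible variety over $K$, birational to $M_{1,11}$. Then $V(K)$ is dense in $\prod_{v\in S}V(K_v)$ for every finite set of places $S$ such that the family $(K_v)_{v\in S}$ is admissible. In particular, if $[K:\Q]\le3$ then $V$ satisfies weak approximation.
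\end{thm}

\begin{proof}
The varieties $V$ and $X_K$ have a common nonempty Zariski open subset, and its local points are dense in those of both. So it is enough to consider $V=X_K$.

Let $U_v\subset X(K_v)$, $v\in S$, be nonempty open subsets, and choose $\gamma$ as in Theorem \ref{density-thm}. Since $X_3\subset X_4$, each $\gamma(U_v)$ meets $X_4(K_v)$ in a nonempty open subset. Hence, it meets $X_4^\circ(K_v)$ in a nonempty open subset. By Lemma \ref{model-lem}, $X_4^\circ$ is open in $\P^5$. Weak approximation for $\P^5$ gives a point $\eta\in X_4^\circ(K)$ that lies in $\gamma(U_v)$ for all $v\in S$. The isomorphism $\gamma:D_\gamma\to\gamma(D_\gamma)$ is defined over $\Q$. So $\gamma^{-1}(\eta)$ is a $K$-point of $X$ lying in every $U_v$.
\end{proof}

\subsection{Consequences}\label{cons-sec}

\begin{cor}\label{indep-cor}
Let $[K:\Q]\le3$, and let $S$ be a finite set of places of $K$. For each $v\in S$ fix a solution in $K_v$ of the system
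$$y_i^2=x_i^3+\alpha x_i+\beta\quad(i=1,\ldots,10),\qquad 4\alpha^3+27\beta^2\neq0.$$
Then there is a solution in $K$, arbitrarily close to all the given ones, for which the ten points $(x_i,y_i)$ are linearly independent over $\Z$.
\end{cor}

\begin{proof}
The system defines a smooth variety which, by Sec.\ \ref{X-sec}, is birational to $X\times\G_m$. By Theorem \ref{WA-thm}, it satisfies weak approximation. Choose eleven more places $v_0,\ldots,v_{10}$ outside $S$, of residue characteristic $>3$. At each of them we require that the equation be integral with good reduction. At $v_0$ we also require that the reduction of $x^3+\alpha x+\beta$ be irreducible. At $v_i$, for $i\ge1$, we also require that $P_i$ reduce to a point of order $2$, and that the other nine points reduce to the origin. All these conditions are open and nonempty.

Let $(E;P_\bullet)$ be a solution over $K$ satisfying them, and suppose that $\sum n_iP_i=0$ is a nontrivial relation. The condition at $v_0$ gives $E(K)[2]=0$. So after dividing by a power of $2$ we may assume that some $n_i$ is odd. Reducing the relation at $v_i$ we get a contradiction.
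\end{proof}

Recall that a variety over a number field has the {\it Hilbert property} if its set of rational points is not thin. By a theorem of Ekedahl and Colliot-Th\'el\`ene, weak approximation implies the Hilbert property. The latter is preserved by finite extensions of the ground field (see \cite[Secs.\ 3.2, 3.5]{Se}). So Theorem \ref{WA-thm} for $K=\Q$ gives the following.

\begin{cor}\label{HP-cor}
The variety $M_{1,11}$ has the Hilbert property over every number field.
\end{cor}

\begin{rems}
1. We do not prove weak approximation over fields of degree greater than $3$. The bound comes from Lemmas \ref{one-place-lem} and \ref{capture-lem}. For a field of degree $d$ the second lemma needs $d$ free points, and the first uses up to $d+2$ further points. All of them have to fit into $X_8$, which requires $2d+2\le8$.

\noindent
2. Theorem \ref{WA-thm} is not expected to hold for all $n$. The proof of Corollary \ref{indep-cor} shows that weak approximation for $M_{1,n}$ over $\Q$, even away from a finite set of places, gives infinitely many elliptic curves of rank at least $n-1$. According to the heuristic of \cite{PPVW}, this should be impossible for $n\ge23$. Our argument gives nothing for $n\ge12$. There the $j$-invariant is the Iitaka fibration of $M_{1,n}$, so every birational automorphism permutes its fibers, and $\sigma$ has no analogue.
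\end{rems}

\end{document}
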